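# Exponential convergence of the noncommutative moment hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pironio, Navascués and Acín proved that their semidefinite hierarchy converges for Archimedean constraints, but gave no rate. We prove that it converges exponentially, for every objective, when the constraints satisfy a Mangasarian–Fromovitz type condition and their C\*-algebra has the local lifting property. The bound is uniform over matrix-valued objectives, and the lifting property is necessary for this uniformity. For strictly star-shaped feasible sets no lifting hypothesis is needed, and relaxed solutions round to exactly feasible matrices. For homogeneous constraints the constants are explicit and the exponential rate is sharp. For Bell problems we improve the Coudron–Vidick commutator bound from $O(\ell^2/\sqrt k)$ to $8/(k-3)$.

## 1. Introduction

### 1.1 Setting

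We work in the free $*$-algebra $\mathbb C\langle x\rangle$ on hermitian variables $x_1,\dots,x_n$. Non-hermitian variables are split into real and imaginary parts, which does not change the relaxations. A *tuple* $X$ consists of $n$ bounded self-adjoint operators on a Hilbert space. We write $\|X\|=\max_i\|X_i\|$ and call $X$ *contractive* if $\|X\|\le1$.

Fix finite sets $Q$ (inequalities) and $E$ (equalities) of hermitian polynomials of degree at most $d$, where $d\ge2$. Put $G=Q\cup E\cup(-E)$. Let $S$ be the class of *feasible* tuples, those with $g(X)\succeq0$ for all $g\in G$. We assume $S\ne\emptyset$.

Let $M_k^{(s)}$ be the cone of sums of terms $a^*ga$, where $g\in G\cup\{1\}$, $a$ is a $1\times s$ row of polynomials, and $2\deg a+\deg g\le2k$. We always assume that $G$ is **Archimedean**. After rescaling the variables, this means
$$1-x_i^2\in M^{(1)}_\kappa\quad(i=1,\dots,n)\qquad\text{for some }\kappa\ge1 .$$

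A *level-$k$ functional* is a hermitian linear functional $L$ on $s\times s$ matrix polynomials of degree at most $2k$, with $L(I)=1$ and $L\ge0$ on $M_k^{(s)}$. For a hermitian matrix polynomial $p=\sum_wp_ww$, put $\|p\|_1=\sum_w\|p_w\|$ and
$$p^\star=\inf_{X\in S,\ \|\phi\|=1}\langle\phi,p(X)\phi\rangle,\qquad p^k=\inf\{L(p):L\text{ of level }k\}.$$
For $s=1$ these are the problem and the relaxations of [PNA]. For $1\le r\le k$, the worst-case error is
$$\Delta_r(k)=\sup\{p^\star-p^k:\ s\ge1,\ \deg p\le2r,\ \|p\|_1\le1\}.$$

### 1.2 Previous results

The main theorem of [PNA] says that $p^k\to p^\star$. It is dual to the Helton–McCullough Positivstellensatz [HM]. Section 3.4 of [PNA] raises the question of the speed of convergence. The best results I know are the following.

* **Rates.** Rates for the Pauli algebra were obtained in 2026 by Klep, Leijenhorst and Magron [KLM] and by Almasi, Bugár, Rouzé and Brown [ABRB]. The latter describe theirs as the first rate for any family of noncommutative problems. Polynomial rates are known for commuting variables; see [BM].
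* **Exactness.** A finite level is exact for certain special constraints. These include isometries [HMP], monic linear matrix inequalities [HKM, JKM], and free products of free group algebras and finite-dimensional algebras [JKLM].
* **Rounding.** For Bell problems with $\ell$ outcomes, Coudron and Vidick [CV] round level $k$ to measurements whose commutators have norm $O(\ell^2/\sqrt k)$.
* **Obstructions.** Finite convergence can fail for Bell problems [F+]. Lin's theorem $\mathrm{MIP}^{co}=\mathrm{coRE}$ shows that they have no computable rate [Lin].

Any general effective rate therefore needs a hypothesis beyond the Archimedean one.

### 1.3 New results

Call $X$ *$\varepsilon$-feasible* if $\|X\|\le2$ and $g(X)\succeq-\varepsilon$ for all $g\in G$.

**Definition.** The constraints are **regular** if there are $\Lambda,\varepsilon_0>0$ with the following property. For $0<\varepsilon\le\varepsilon_0$ and every $\varepsilon$-feasible $X$, there is a tuple $Y$ on the same space with
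$$\|Y-X\|\le\Lambda\varepsilon,\qquad h(Y)=0\ \ (h\in E),\qquad q(Y)\succeq\varepsilon\ \ (q\in Q).$$

This is an operator-norm form of the Mangasarian–Fromovitz condition (see Lemma 7). It does not involve the objective. Related conditions were used in [A+] to derive optimality conditions.

Let $\mathcal A$ be the C\*-completion of $\mathbb C\langle x\rangle$ for the seminorm $\sup_{X\in S}\|f(X)\|$. Its unital representations are exactly the feasible tuples. It has the **local lifting property (LLP)** if every unital completely positive (ucp) map from $\mathcal A$ to a quotient $\mathcal B/\mathcal J$ has a ucp lift on each finite-dimensional operator subsystem. Nuclear algebras have the LLP [CE], and full unital free products preserve it [Pi].

**Theorem A.**

1. For any Archimedean constraints, $\lim_k\Delta_r(k)=0$ for every $r$ if and only if $\mathcal A$ has the LLP.
2. Suppose that the constraints are regular and $\mathcal A$ has the LLP. Then there are $C,c,k_0>0$, depending only on the constraints, with the following property. For $k\ge r+k_0$ and every level-$k$ functional $L$, there are $Y\in S$ and a unit vector $\phi$ such that
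$$|L(p)-\langle\phi,p(Y)\phi\rangle|\le C\,r\,e^{-c(k-r)}\|p\|_1\qquad(\deg p\le2r).\tag{1}$$
In particular,
$$0\le p^\star-p^k\le C\,r\,e^{-c(k-r)}\|p\|_1 .$$

Part 2 is the main result. Part 1 is close in spirit to the Passer–Paulsen characterization of the lifting property [PP]. It shows that the LLP cannot be removed from part 2 unless regularity already implies it.

**Theorem B.** Suppose that $E=\emptyset$ and that $S$ is *strictly star-shaped*: for some $\rho>0$,
$$q(tX)\succeq\rho(1-t)\qquad(q\in Q,\ X\in S,\ 0\le t\le1).$$
Then the conclusion of Theorem A(2) holds, and $Y$ consists of matrices of size at most $s(1+n+\dots+n^k)$.

Unlike the extraction theorem of [PNA], this needs no rank condition.

**Theorem C.** Let $G$ consist of the polynomials $1-x_i^2$ and polynomials $\beta_j-f_j$. Assume that $\beta_j\ge0$ and that each $f_j$ is hermitian and homogeneous of degree between $1$ and $d$, with $\|f_j\|_1\le1$. Let $L$ be a level-$k$ functional with $k>r+d$.

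1. If $\beta_j\ge\beta$ for all nonlinear $f_j$, where $0<\beta\le1$, then there are feasible matrices $Y$ and a unit vector $\phi$ with
$$|L(p)-\langle\phi,p(Y)\phi\rangle|\le4r\|p\|_1\exp\Big(-\frac{\beta(k-d-r)}{3d^2}\Big)\qquad(\deg p\le2r).$$
2. For arbitrary $\beta_j\ge0$, there are contractive matrices $Y$ and a unit vector that reproduce $L$ exactly up to degree $2r$ and satisfy
$$g(Y)\succeq-\frac{2d(d-1)}{k-d-r}\qquad(g\in G).$$

These bounds do not depend on $n$, on $s$, or on the number of constraints. Section 3.2 shows that for $d=2$ the exponent $\beta k$ in part 1 and the order $1/k$ in part 2 are optimal up to absolute constants. Section 3.3 shows that every Archimedean problem can be rewritten so that part 2 applies.

**Corollary D (logarithmic degree bound).** Assume the hypotheses of Theorem A(2), B or C(1). If $\deg p\le2r$ and $p(X)\succeq\varepsilon>0$ on $S$, then $p\in M_k^{(s)}$ for some
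$$k\le r+C'\log(2r\|p\|_1/\varepsilon),$$
where $C'$ depends only on the constraints.

For a fixed problem, accuracy $\varepsilon$ is thus reached by a semidefinite program of size polynomial in $1/\varepsilon$.

**Corollary E (Bell problems).** Every bipartite correlation at level $k\ge4$ of the hierarchy equals $\langle\phi,A_x^aB_y^b\phi\rangle$ for finite-dimensional POVMs satisfying
$$\|[A_x^a,B_y^b]\|\le 8/(k-3).$$

**Method and credit.** A level-$k$ functional gives operators that satisfy the constraints on vectors generated by short words. We first make the violation small on the remaining vectors. We then halve it repeatedly, giving up a fixed number of levels each time. Smooth truncation by word length comes from [CV]. Loring and Shulman [LS] used approximately central cutoffs to lift softened homogeneous relations. Lemma 3(b) is the IMS localization formula for Schrödinger operators, and the weight in Section 3.1 is in the spirit of Agmon estimates.

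## 2. Levels

Let $X$ be a tuple and $H_0$ a nonzero finite-dimensional subspace, called the *root*. Put
$$H_j=\operatorname{span}\{w(X)H_0:|w|\le j\},\qquad H_{-1}=0 .$$
Let $P_j$ be the projection onto $H_j$, and let $P_j^\perp=1-P_j$. We say that $X$ is *feasible to level $b$* if $P_bg(X)P_b\succeq0$ for all $g\in G$.

Write $X'\equiv_aX$ if $X'$ acts on a Hilbert space containing $H_a$ and $X_i'=X_i$ on $H_{a-1}$. The two tuples then have the same spaces $H_j$ for $j\le a$. Also $w(X')=w(X)$ on $H_j$ whenever $j+|w|\le a$.

**Lemma 1.** Let $L$ be a level-$k$ functional, and suppose $b=k-\kappa-\lfloor d/2\rfloor\ge0$. There are a contractive tuple $X$ on a space of dimension at most $s(1+\dots+n^k)$, a root $H_0$, and a unit vector $\phi\in\mathbb C^s\otimes H_0$ such that $X$ is feasible to level $b$ and
$$L(p)=\langle\phi,p(X)\phi\rangle\qquad(\deg p\le2(k-\kappa)).$$

*Proof.* Give the rows of degree at most $k$ the form $\langle a,a'\rangle=L(a^*a')$, and divide by its null space. Let $H$ be the image of the rows of degree at most $k-\kappa$. For such a row, $a^*(1-x_i^2)a\in M_k^{(s)}$, so $\|x_ia\|\le\|a\|$. Multiplication by $x_i$, followed by projection onto $H$, is therefore a well-defined self-adjoint contraction $X_i$ on $H$.

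Split a word $w$ as $u^*v$ or $u^*x_iv$ with $|u|=|v|$. This gives
$$\langle a,w(X)a'\rangle=L(a^*wa')\quad\text{if }\deg a,\deg a'\le k-\kappa-\lfloor|w|/2\rfloor .$$
Let $H_0$ be the image of the constant rows, and let the components of $\phi$ be the $s$ unit rows. For $j\le k-\kappa$, the space $H_j$ is the image of the rows of degree at most $j$. Both claims now follow from the displayed identity. ∎

**Lemma 2.** Let $X,Y$ be contractive, with $Y$ acting on a space containing $H_r$. Suppose $\|(Y_i-X_i)|_{H_{r-1}}\|\le\delta$ for all $i$. Then for unit $\phi\in\mathbb C^s\otimes H_0$ and $\deg p\le2r$,
$$|\langle\phi,p(Y)\phi\rangle-\langle\phi,p(X)\phi\rangle|\le2r\delta\|p\|_1 .$$

*Proof.* For $|v|\le r$, telescope $v(Y)-v(X)$ on $H_0$, keeping the $Y$'s on the left and the $X$'s on the right. This gives $\|(v(Y)-v(X))|_{H_0}\|\le r\delta$. Now write each word of $p$ as $u^*v$ with $|u|,|v|\le r$. ∎

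For an eventually constant real sequence $u$, let $u(N)$ act as $u(j)$ on $H_j\ominus H_{j-1}$. On $(\bigcup_jH_j)^\perp$, which reduces $X$, let it act as the eventual value of $u$.

Each $X_i$ is block tridiagonal in this decomposition, so each $g(X)$ has block bandwidth at most $d$. A single block diagonal of an operator has norm at most that of the operator. From now on, $K$ and the constants in $O(\cdot)$ depend only on the constraints and the fixed data in the hypotheses.

**Lemma 3.**

(a) If $|u(j+1)-u(j)|\le\lambda$ for all $j$, then $\|[u(N),X_i]\|\le2\lambda\|X_i\|$.

(b) Let $\|X\|\le2$, $m\ge1$ and $b\ge m+d$. Let $\theta$ equal $0$ up to $b-m$, equal $\pi/2$ from $b$ on, and be linear in between. Put $\sigma=\sin\theta(N)$ and $\gamma=\cos\theta(N)$. Then for $g\in G$,
$$g(X)=\gamma g(X)\gamma+\sigma g(X)\sigma+J_g,\qquad\|J_g\|\le K/m^2,\qquad J_gP_{b-m-d}=0 .$$

*Proof.* (a) The commutator has two nonzero block diagonals, each of norm at most $\lambda\|X_i\|$.

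(b) The $(i,j)$ block of $J_g$ is that of $g(X)$ multiplied by $1-\cos(\theta(i)-\theta(j))$. Only $|i-j|\le d$ matters. There the factor is at most $(\pi d/2m)^2/2$, and it vanishes if $j\le b-m-d$. ∎

We will also use an elementary fact: if $R=R^*$ and $RP_a=0$, then $R\succeq-\|R\|P_a^\perp$.

## 3. Homogeneous constraints

### 3.1 Proof of Theorem C

Lemma 1, with $\kappa=1$, gives $X$ feasible to level $b=k-d$. We take $Y_i=TX_iT$, where $T$ is a function of $N$ with $0\le T\le1$ that vanishes on levels $\ge b$. Then $Y$ is contractive.

Let $f=f_j$ have degree $m$. A word of length $m$ evaluates to
$$TX_{i_1}T^2X_{i_2}T^2\cdots T^2X_{i_m}T .$$
From each inner $T^2$, move one factor to the left end and the other to the right end. This takes $m(m-1)$ swaps. Hence
$$f(Y)=T^mf(X)T^m+R,\tag{2}$$
where $R$ is a linear combination of terms $V[T,X_i]V'$ whose coefficients have total absolute value at most $m(m-1)\|f\|_1$. Here $V$ and $V'$ are products of $T$'s and of $m-1$ letters of $X$ in all. Since $T=P_bT$,
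$$\beta_j-f(Y)\succeq\beta_j(1-T^{2m})-R\succeq\beta_j(1-T)-R.\tag{3}$$
If $m=1$ then $R=0$, so linear constraints hold exactly.

*Part 2.* Let $T$ equal $1$ up to level $r$ and decrease linearly to $0$ at level $b$. Lemma 3(a) gives $\|R\|\le2d(d-1)/(b-r)$. Since $Y\equiv_rX$, Lemma 2 applies with $\delta=0$.

*Part 1.* Put
$$c=\frac{\beta}{3d^2},\qquad u(j)=\min\{1,e^{-c(b-j)}\},\qquad U=u(N),\qquad T=1-U .$$
The function $\log u$ is $c$-Lipschitz. Estimating the two off-diagonals gives
$$\|U^{\mp1/2}X_iU^{\pm1/2}\|\le1+2(e^{c/2}-1)\le e^c,$$
$$\|U^{-1/2}[T,X_i]U^{-1/2}\|\le4\sinh(c/2)\le2ce^c .$$
Since $T$ commutes with $U$, it follows that
$$\|U^{-1/2}RU^{-1/2}\|\le2d^2c\,e^{cd}\le\tfrac23e^{1/6}\beta\le\beta .$$
Thus $R\preceq\beta U$, and (3) shows that $Y$ is feasible.

Finally, $Y_i-X_i=-TX_iU-UX_i$ has norm at most $2u(r)$ on $H_{r-1}$. Lemma 2 gives the stated bound. ∎

### 3.2 Sharpness

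Let $z=x_1+ix_2$ and $0<\mu\le1$. Take the constraints $1-x_1^2$, $1-x_2^2$ and
$$g=\tfrac18\big(\mu/4+z^*z-(1+\mu)zz^*\big).$$
The quadratic part of $g$ has $\|\cdot\|_1$-norm $(1+\mu)/2\le1$. So Theorem C applies with $d=2$ and $\beta=\mu/32$.

If $g(X)\succeq-\varepsilon$ and $Z=X_1+iX_2$, then $(1+\mu)\|Z\|^2\le\mu/4+\|Z\|^2+8\varepsilon$. That is,
$$\|Z\|^2\le\tfrac14+8\varepsilon/\mu.\tag{4}$$
For $p=-z^*z$ we therefore have $p^\star=-1/4$, attained at $Z=1/2$.

On $\ell^2(\mathbb Z)$, define the contraction $Ze_j=\sqrt{a_j}\,e_{j+1}$, where
$$a_j=\tfrac14+\tfrac34(1+\mu)^{\min(j-k,\,0)} .$$
Then $g(X)e_j=0$ for all $j\le k$. So $L(f)=\langle e_0,f(X)e_0\rangle$ is a level-$k$ functional, and $L(p)=-a_0$. Together with Theorem C(1), this gives, for $k\ge4$,
$$\tfrac34e^{-32\beta k}\le p^\star-p^k\le16\,e^{-\beta(k-3)/12}.$$
In particular, no finite level is exact.

Now take $\mu=1/k$. By (4), any tuple and vector reproducing $L(z^*z)$ must violate $g$ by at least $3/(32ek)$. So the order $1/k$ in Theorem C(2) is optimal as a bound uniform in the constraints.

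### 3.3 Every Archimedean problem has a homogeneous form

Add a variable $x_0$. Impose $1-x_i^2\succeq0$ for $0\le i\le n$, together with $x_0\succeq0$ and $\pm i[x_0,x_j]\succeq0$. Replace each $g$ by the hermitian part of its homogenization, normalized in $\|\cdot\|_1$. Replace $p$ by the hermitian part of the homogenization of $p-\|p\|_1$ to degree $D=\deg p+1$.

In an irreducible feasible tuple, $X_0$ is a scalar $t\in[0,1]$. If $t=0$, the objective vanishes. If $t>0$, then $X/t\in S$ and the objective is $t^D(p(X/t)-\|p\|_1)\preceq0$. The new optimal value is therefore $p^\star-\|p\|_1$.

Theorem C(2) applies to the new problem. Theorem C(1) applies once its constraints are relaxed by any $\beta\in(0,1]$.

### 3.4 Proof of Corollary E

In the Bell problem the variables are projections, each measurement sums to $1$, and the two parties commute. Since $1-x^2=(1-x)^2+2(x-x^2)$, Lemma 1 applies with $\kappa=1$ and $d=2$.

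The resulting operators form POVMs. They sum to $1$, and $L(a^*x_ia)=L(a^*x_i^2a)\ge0$ for $\deg a\le k-1$.

Let $T$ equal $1$ up to level $1$ and decrease linearly to $0$ at level $k-2$. In each POVM, replace the first element $X$ by $1-T(1-X)T$ and every other element $X$ by $TXT$. The results are POVMs that act on $\phi$ as before, so the correlation is unchanged.

Up to sign, a commutator between the parties is $[TZT,TZ'T]$, where $Z,Z'$ are tridiagonal contractions with $P_{k-2}[Z,Z']P_{k-2}=0$. In the expansion (2) the main term vanishes. Four error terms remain, each of norm at most $2/(k-3)$. ∎

## 4. Halving the violation

The next lemma is the key step. The number $\ell$ of levels lost does not depend on $\varepsilon$.

**Lemma 4.** Suppose the constraints are regular. There are $\varepsilon_1\in(0,\varepsilon_0]$, $\Lambda'>0$ and an integer $\ell\ge1$ with the following property. Let $\|X\|\le2$, $0<\varepsilon\le\varepsilon_1$ and $a\ge\ell$, and suppose
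$$g(X)\succeq-\varepsilon P_a^\perp\qquad(g\in G).\tag{5}$$
Then there is $X'\equiv_{a-\ell}X$ on the same space with $\|X'-X\|\le\Lambda'\varepsilon$ and
$$g(X')\succeq-\tfrac\varepsilon2P_{a-\ell}^\perp\qquad(g\in G).$$

*Proof.* We may assume $\Lambda\varepsilon_0\le1$. Fix $\alpha\ge1$, depending only on $G$ and $\Lambda$, such that
$$\|g(X+D)-g(X)\|\le(\alpha-1)\varepsilon\quad\text{whenever }\|X\|\le2,\ \|D\|\le\Lambda\varepsilon\le1.\tag{6}$$
We choose $\eta\in(0,\varepsilon_0]$ and an integer $m$ at the end. Set
$$\varepsilon_1=\frac{\eta}{4\alpha},\qquad\ell=2m+d,\qquad t=\frac{\alpha\varepsilon}\eta\le\frac14 .$$

*Construction.* The tuple $X$ is both $\varepsilon$-feasible and $\eta$-feasible. Regularity at these two scales gives tuples $D$ and $W$ with $\|D\|\le\Lambda\varepsilon$, $\|W\|\le\Lambda\eta$ and
$$h(X+D)=h(X+W)=0\ \ (h\in E),\qquad q(X+W)\succeq\eta\ \ (q\in Q).$$

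Let $\chi$ be the function of $N$ that is $0$ up to level $a-m$, is $1$ from level $a$ on, and is linear in between. Take $\sigma,\gamma,J_g$ from Lemma 3(b) with $b=a-m$. Then
$$P_a^\perp\preceq\chi^2\preceq\sigma^2,\qquad\chi P_a^\perp=\sigma P_a^\perp=P_a^\perp,\qquad\gamma P_a^\perp=0 .$$
Define
$$X'=X+\chi D\chi+t\,\sigma W\sigma .$$
Then $X'=X$ on $H_{a-2m}$, and $\|X'-X\|\le\Lambda'\varepsilon$ with $\Lambda'=\Lambda(1+\alpha)$.

*Expansion.* Let $g'[D]$ be the derivative of $g$ at $X$ in the direction $D$. It is a linear combination of terms $u(X)D_iv(X)$, with $u,v$ words. Moving the cutoffs past $u(X)$ and $v(X)$ by Lemma 3(a) gives
$$g'[\chi D\chi]=\chi g'[D]\chi+O(\varepsilon/m),\qquad g'[\sigma W\sigma]=\sigma g'[W]\sigma+O(\eta/m).$$
No cutoff has to pass $D$ or $W$.

Apply Taylor's formula to $g(X')$, $g(X+D)$ and $g(X+W)$. We obtain
$$g(X')=g(X)+\chi\big(g(X+D)-g(X)\big)\chi+t\sigma\big(g(X+W)-g(X)\big)\sigma+R_g,\tag{7}$$
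where, using $t\eta=\alpha\varepsilon$ and $\varepsilon\le\eta$,
$$\|R_g\|=O(\varepsilon^2+\varepsilon/m+t\eta/m+t\eta^2)\le K\varepsilon(\eta+1/m).$$
Moreover $R_gP_{a-\ell}=0$, because $g(X')=g(X)$ and $\chi=\sigma=0$ on $H_{a-\ell}$.

*Equalities.* Applying (5) to $\pm h$ gives $\|h(X)\|\le\varepsilon$ and $P_ah(X)P_a=0$. The positive operator $h(X)+\varepsilon P_a^\perp$ then has zero compression to $H_a$, so it vanishes on $H_a$. Thus $h(X)=P_a^\perp h(X)P_a^\perp$, and (7) becomes
$$h(X')=-t\,h(X)+R_h.\tag{8}$$

*Inequalities.* By Lemma 3(b),
$$q(X)-t\sigma q(X)\sigma=(1-t)q(X)+t\gamma q(X)\gamma+tJ_q\succeq-\varepsilon\sigma^2+tJ_q .$$
Here we used (5), which also gives $\gamma q(X)\gamma\succeq0$. By (6), the $\chi$-term of (7) is at least $-(\alpha-1)\varepsilon\sigma^2$. Finally, $t\sigma q(X+W)\sigma\succeq\alpha\varepsilon\sigma^2$. The multiples of $\sigma^2$ cancel, leaving
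$$q(X')\succeq tJ_q+R_q,\qquad\|tJ_q\|\le\frac{K\alpha\varepsilon}{\eta m^2}.\tag{9}$$

*Choice of constants.* Choose $\eta$ small, and then $m$ large, so that $\|R_g\|\le\varepsilon/4$ and $\|tJ_q\|\le\varepsilon/4$. These choices do not depend on $\varepsilon$, $a$ or $X$. The right sides of (8) and (9) then have norm at most $\varepsilon/2$ and vanish on $H_{a-\ell}$. This proves the lemma. ∎

To start the iteration we need the following property.

> **Closing property.** For every $\varepsilon>0$ there is $\ell_0$ such that every contractive $X$, feasible to a level $b\ge\ell_0$, admits an $\varepsilon$-feasible $X'\equiv_{b-\ell_0}X$ with $\|X'\|\le3/2$.

**Proposition 5.** Regularity and the closing property imply the conclusion of Theorem A(2). If $X'$ can always be taken on the space of $X$, then $Y$ acts on the space given by Lemma 1.

*Proof.* Shrink $\varepsilon_1$ so that $2\Lambda'\varepsilon_1\le1/2$. Take $\ell_0$ from the closing property for $\varepsilon_1/2$. Take $m_0$ with $K/m_0^2\le\varepsilon_1/2$, where $K$ is the constant of Lemma 3(b). Put
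$$k_0=\kappa+\lfloor d/2\rfloor+\ell_0+m_0+2d,\qquad a=k-k_0\ge r .$$

Take $X,\phi,b$ from Lemma 1. The closing property gives an $(\varepsilon_1/2)$-feasible $X^{(0)}\equiv_{b-\ell_0}X$. This tuple is feasible to level $b'=b-\ell_0-d$. Lemma 3(b), with parameters $b'$ and $m_0$, gives
$$g(X^{(0)})\succeq-\tfrac{\varepsilon_1}2\sigma^2+J_g\succeq-\varepsilon_1P_a^\perp .$$

Now apply Lemma 4 a total of $j=\lfloor(a-r)/\ell\rfloor$ times. The norms stay at most $3/2+2\Lambda'\varepsilon_1\le2$. We obtain a $2^{-j}\varepsilon_1$-feasible tuple $X^{(j)}\equiv_rX$.

Regularity gives a feasible, hence contractive, $Y$ with $\|Y-X^{(j)}\|\le\Lambda\varepsilon_12^{-j}$. Since $X^{(j)}=X$ on $H_{r-1}$, Lemma 2 applies to $X$ and $Y$. It gives (1) with $c=(\log2)/\ell$. ∎

## 5. Proof of Theorem A

**Lemma 6.** Suppose $\mathcal A$ has the LLP. For all $r\ge1$ and $\delta>0$ there is $\ell_0$ with the following property. Let $X$ be contractive and feasible to a level $b\ge\ell_0$, and put $a=b-\ell_0$. Then there is $Y\in S$, on a space containing $H_a$, with
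$$\|P_aw(Y)P_a-P_aw(X)P_a\|\le\delta\qquad(|w|\le2r).$$

*Proof.* Otherwise, take a counterexample $X^\nu$ for each $\ell_0=\nu$, and let $F_\nu$ be its space $H_{b_\nu-\nu}$. Let $\Phi_\nu(f)$ be the compression of $f(X^\nu)$ to $F_\nu$. These maps define a unital map
$$\Phi:\mathbb C\langle x\rangle\to\mathcal C=\prod_\nu B(F_\nu)\Big/\bigoplus_\nu B(F_\nu).$$
For $g\in G\cup\{1\}$ and finitely many polynomials $f_i$, the matrix $[\Phi_\nu(f_i^*gf_j)]$ is positive once $\nu\ge\max_i\deg f_i$. Hence $[\Phi(f_i^*gf_j)]\succeq0$.

Represent $\mathcal C$ faithfully and unitally on a Hilbert space $\mathcal K$. Give $\mathbb C\langle x\rangle\otimes\mathcal K$ the positive semidefinite form
$$\langle f\otimes\xi,f'\otimes\xi'\rangle=\langle\xi,\Phi(f^*f')\xi'\rangle .$$
Left multiplication by any element of $\bigcup_kM_k^{(1)}$ is positive for this form. So the $x_i$ define a contractive feasible tuple on the Hilbert space completion, and $\Phi$ is the compression of this representation to $1\otimes\mathcal K$. Thus $\Phi$ induces a ucp map $\mathcal A\to\mathcal C$.

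By the LLP, it has a ucp lift $(\Psi_\nu)$ on the operator system spanned by the words of length at most $2r$. For these words, $\|\Psi_\nu(w)-\Phi_\nu(w)\|\to0$. By the theorems of Arveson and Stinespring, each $\Psi_\nu$ is the compression to $F_\nu$ of a representation of $\mathcal A$. For large $\nu$ this contradicts the choice of $X^\nu$. ∎

### Part 2

By Proposition 5, it suffices to prove the closing property. Take $Y$ from Lemma 6 with $r=1$. For a unit vector $\xi\in H_{a-1}$, put $\zeta=X_i\xi\in H_a$. Then
$$\|Y_i\xi\|^2\le\|\zeta\|^2+\delta,\qquad\operatorname{Re}\langle\zeta,Y_i\xi\rangle\ge\|\zeta\|^2-\delta .$$
Hence $\|Y_i\xi-X_i\xi\|^2\le3\delta$.

On the space of $Y$, define
$$Z_i=(X_i-Y_i)P_{a-1},\qquad X_i'=Y_i+Z_i+Z_i^*P_{a-1}^\perp .$$
The operator $P_{a-1}Z_i$ is self-adjoint, so $X_i'$ is self-adjoint. Also $X'\equiv_aX$ and $\|X'-Y\|\le2\sqrt{3\delta}$. Since $Y$ is feasible, for small $\delta$ the tuple $X'$ is $\varepsilon$-feasible and has norm at most $3/2$. ∎

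### Part 1

If $\mathcal A$ has the LLP, then Lemmas 1 and 6 give $\Delta_r(k)\le\delta$ for all large $k$.

For the converse we use Kirchberg's theorem [Ki]: $\mathcal A$ has the LLP if and only if the minimal and maximal C\*-norms agree on the algebraic tensor product $B(\ell^2)\odot\mathcal A$. The Choi-matrix argument below follows the method of [Mc, JKLM].

Let $f\in B(\ell^2)\odot\mathbb C\langle x\rangle$, put $p=\|f\|_{\min}^2-f^*f$, and let $\varepsilon>0$. Each upper-left $s\times s$ corner $p_s$ is positive on $S$, and $\|p_s\|_1\le\|p\|_1$. By hypothesis there is a single $k\ge d$ such that
$$L(p_s+\varepsilon)\ge0\quad\text{for all }s\text{ and all level-}k\text{ functionals }L.\tag{10}$$

Let $W=[W_{ab}]$ be the direct sum, over $g\in G\cup\{1\}$, of the matrices $[u^*gv]$ indexed by words of length at most $k-\lceil\deg g/2\rceil$. Let $\mathcal V$ be the complex span of the scalar level-$k$ functionals. The map $L\mapsto L(W)=[L(W_{ab})]$ is injective on $\mathcal V$. We may therefore define
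$$\Theta(L(W))=(\mathrm{id}\otimes L)(p+\varepsilon)\in B(\ell^2)\qquad(L\in\mathcal V).$$

This map is completely positive. Indeed, suppose $[L_{ij}(W)]\succeq0$, and take vectors $\xi_i\in\mathbb C^s\subset\ell^2$. The functional
$$F\mapsto\sum_{i,j}\langle\xi_i,(\mathrm{id}\otimes L_{ij})(F)\xi_j\rangle$$
is hermitian and nonnegative on $M_k^{(s)}$. Add an arbitrarily small positive multiple of a level-$k$ functional and normalize. By (10), the displayed functional is nonnegative at $p_s+\varepsilon$. Finitely supported vectors are dense in $\ell^2$, so complete positivity follows.

Let $L_0$ be the average of a basis of $\mathcal V$ consisting of level-$k$ functionals. Every matrix $L(W)$ is supported on the range of $L_0(W)$. Conjugating by $L_0(W)^{-1/2}$ on that range turns the domain of $\Theta$ into an operator system. Arveson's theorem therefore extends $\Theta$ to a completely positive map on the full matrix algebra. Let $[\Gamma_{ab}]\succeq0$ be its Choi matrix.

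Every state of $\mathcal A$ restricts to an element of $\mathcal V$, and states separate points. Hence
$$p+\varepsilon=\sum_{a,b}\Gamma_{ab}\otimes W_{ab}\quad\text{in }B(\ell^2)\odot\mathcal A .$$
The matrices $\Gamma$ and $W$ are positive over $B(\ell^2)$ and $\mathcal A$ respectively. Factoring both shows that the right side is a sum of hermitian squares. So $\|f\|_{\max}^2\le\|f\|_{\min}^2+\varepsilon$. Since $\varepsilon$ is arbitrary and such $f$ are dense in the maximal norm, the two norms agree. ∎

## 6. Proofs of Theorem B and Corollary D

**Lemma 7.** Let $E=\emptyset$. Suppose there are $\lambda\ge0$ and hermitian polynomials $v=(v_1,\dots,v_n)$ with
$$\lambda q(X)+q'[v(X)]\succeq2\qquad(q\in Q,\ X\in S),$$
where the derivative is taken at $X$. Then the constraints are regular.

*Proof.* A sequence of $\varepsilon_\nu$-feasible tuples with $\varepsilon_\nu\to0$ defines a feasible tuple in the quotient of bounded sequences by null sequences. It follows that, for small $\varepsilon_0$, the left side is at least $1$ on all $\varepsilon_0$-feasible tuples.

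For $\varepsilon$-feasible $X$, put $Y=X+3\varepsilon v(X)$. For small $\varepsilon$,
$$q(Y)=(1-3\lambda\varepsilon)q(X)+3\varepsilon\big(\lambda q(X)+q'[v(X)]\big)+O(\varepsilon^2)\succeq2\varepsilon-O(\varepsilon^2)\succeq\varepsilon .\qquad∎$$

**Proof of Theorem B.** We check the two hypotheses of Proposition 5.

*Regularity.* For $X\in S$ and $0<\tau\le1$,
$$\rho\tau\preceq q((1-\tau)X)=q(X)-\tau q'[X]+O(\tau^2).$$
For a fixed small $\tau$, this gives $\tau^{-1}q(X)+q'[-X]\succeq\rho/2$. Multiply by $4/\rho$ and apply Lemma 7.

*Closing on the same space.* Suppose this fails for some $\varepsilon$. Take a counterexample $X^\nu$, feasible to level $b_\nu$, for each $\ell_0=\nu$. Let $T_\nu$ equal $1$ up to level $b_\nu-\nu$ and decrease linearly to $0$ at level $b_\nu$. The tuple $T_\nu X^\nu T_\nu$ is contractive and satisfies $T_\nu X^\nu T_\nu\equiv_{b_\nu-\nu}X^\nu$. So it is not $\varepsilon$-feasible.

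Let $X$ and $T$ be the images of these sequences modulo null sequences. By Lemma 3(a), $T$ commutes with $X$. Also $Tq(X)T\succeq0$ for all $q\in Q$.

In an irreducible representation of $C^*(1,X,T)$, the element $T$ is a scalar $t\in[0,1]$. If $t>0$, then $X$ is feasible there, and so is $t^2X$. If $t=0$, then $t^2X=0$ is feasible too. Thus $q(TXT)\succeq0$. So $T_\nu X^\nu T_\nu$ is $\varepsilon$-feasible for large $\nu$, a contradiction. ∎

**Proof of Corollary D.** The rate bounds give $p^k>0$ for some $k$ of the stated size. It suffices to show that $p\in M^{(s)}_{k+\kappa}$, since $\kappa$ can be absorbed into $C'$.

Let $\mathcal M$ be the intersection of $M^{(s)}_{k+\kappa}$ with the space of hermitian matrix polynomials of degree at most $2k$. Telescoping gives $1-w^*w\in M^{(1)}_{k+\kappa}$ for $|w|\le k$. Together with the identity
$$a^*a+b^*b\pm(a^*b+b^*a)=(a\pm b)^*(a\pm b),$$
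this shows that $I$ is an interior point of $\mathcal M$.

If $p\notin\mathcal M$, separation gives a functional $L\ge0$ on $\mathcal M\supseteq M_k^{(s)}$ with $L(I)=1$ and $L(p)\le0$. This contradicts $p^k>0$. ∎

## 7. Examples and limits

Theorem C(1) covers any finite system of norm bounds $\|f_j(X)\|\le\beta_j$ on contractions, with $f_j$ hermitian and homogeneous and $\beta_j>0$. These sets are generally nonconvex. Bounds on commutators or anticommutators are examples.

Theorem A(2) also covers equality constraints.

* **Projections, unitaries, isometries and the Cuntz relations** are regular, by spectral rounding or polar decomposition. Their algebras are nuclear.
* **The deformed oscillator** is $z^*z=1+\mu zz^*$ with $0<\mu<1$. Add the redundant constraint $z^*z+zz^*\preceq R$, where $R>2/(1-\mu)$. An $\varepsilon$-feasible $Z$ has polar form $VB^{1/2}$, with $V$ an isometry and $\|B-1-\mu VBV^*\|\le\varepsilon$. So $B$ is within $\varepsilon/(1-\mu)$ of $B_0=\sum_j\mu^jV^jV^{*j}$, and $VB_0^{1/2}$ is an exact solution with fixed slack in the added constraint. This proves regularity. Taking $\varepsilon=0$ shows that $\mathcal A$ is generated by an isometry, so it is nuclear.
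* **Unions in disjoint variables** of systems satisfying the hypotheses of Theorem A(2) satisfy them again, by [Pi].

Regularity cannot simply be omitted. For the constraint $(1-x^2)^3\succeq0$, the algebra $C[-1,1]$ has the LLP. However, Stengle [St] showed that certificates for $1-x^2+\varepsilon$ need degree at least of order $\varepsilon^{-1/2}$.

No rate is claimed for the value of general Bell problems with exact commutation, in line with [Lin]. The constants in Theorems A(2) and B come from compactness and are not explicit. I do not know whether regularity implies the LLP, or whether regularity alone suffices for scalar objectives.
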